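\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{The outlier transition for random matrices\\ with dependent entries}
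\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Tracy--Widom law and the critical Baik--Ben Arous--P\'ech\'e transition do not require independent matrix entries, or any decay of their correlations. Let $H$ be a real symmetric $N\times N$ matrix that is centred Gaussian, or a sum of independent symmetrically distributed matrices. We assume that $\E H^2$ is close to the identity and that the map $B\mapsto\E HBH$ has a spectral gap. We also assume that the summands and the square root of the entry covariance matrix are smaller than $N^{-1/3}$ by a logarithmic factor. The exponent $1/3$ is optimal. We show that the top eigenvalues of $H$ converge to the Airy process and that the components of its top eigenvectors are jointly Gaussian. Moreover, every critical finite-rank deformation of $H$, in arbitrary deterministic directions, obeys the Bloemendal--Vir\'ag law. The proof uses neither Dyson Brownian motion nor an a priori local law. Its main ingredient is a set of approximate commutation relations for high powers of the creation part of $H$, which do not depend on the model.
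\end{abstract}

\section{Introduction}

This paper is about the largest eigenvalues of $H+VDV^*$. Here $H$ is a random $N\times N$ matrix with spectrum asymptotically equal to $[-2,2]$, and $VDV^*$ is deterministic of fixed rank. An eigenvalue $d>1$ of the deformation creates an \emph{outlier} near $d+1/d$, while an eigenvalue $|d|<1$ creates none. For Gaussian invariant ensembles the change takes place in the window $d=1+wN^{-1/3}$. There the top eigenvalues fluctuate on the scale $N^{-2/3}$, with a limit law that interpolates between the Tracy--Widom and Gaussian laws. This is the BBP transition, found in \cite{BBP,Pec} for complex matrices and in \cite{BV1,BV2} for real ones.

For Wigner matrices, Knowles and Yin \cite{KY1,KY2} described both sides of this window, up to logarithmic factors. Their joint law of the outliers \cite{KY2} depends on the distribution of $H$ and on the geometry of $V$, a failure of universality first seen in \cite{CDF}. Their results stop short of the window itself. It is natural to ask whether universality is restored there, and which features of $H$ are needed for this.

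Three lines of later work bear on this question.
\begin{enumerate}
\item[(a)] Liu and Zou \cite{LZ} proved universality in the critical window for matrices with \emph{independent} symmetric entries whose variances form a rapidly mixing Markov chain. This builds on the work of Sodin \cite{Sod} on band matrices.
\item[(b)] Edge universality holds for undeformed correlated matrices \cite{AC,AEKS}, provided the correlations decay and the covariance dominates a multiple of that of the GOE.
\item[(c)] The theory of intrinsic freeness \cite{BBvH,BvH} treats Gaussian matrices with arbitrary covariance and general sums of independent matrices. Its small parameter is $v=\|\mathrm{Cov}(H)\|^{1/2}$. Bandeira, Cipolloni, Schr\"oder and van Handel \cite{BCSvH} showed that $\E H^2=1$ and smallness of $v$ suffice for the BBP transition to first order. Their error is at least $v^{1/2}\ge N^{-1/4}$, so it does not resolve the fluctuations.
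\end{enumerate}

Our goal is to determine the fluctuations in the setting (c). We need $v\ll N^{-1/3}$, where the exponent cannot be lowered, and a spectral gap, which excludes block diagonal matrices. The covariance may otherwise be arbitrary. It may have rank as low as $N^{5/3}$ up to logarithms, and there need be no basis in which it has any structure. Theorem~\ref{thm:edge} gives the joint limit of the top eigenvalues and eigenvector components of $H$. Our main result, Theorem~\ref{thm:bbp}, gives the limit of the deformed spectrum in the critical window, jointly with that of $H$.

We treat the real symmetry class, and we assume that the summands are symmetrically distributed. We do not optimize the dependence on the gap, so for independent entries \cite{LZ} allows slower mixing than we do. Beyond the critical window we locate the outliers but do not compute their nonuniversal law.

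\subsection{Outline of the proof}

By conditioning we reduce to $H=\sum_a\xi_aA_a$ with independent signs $\xi_a$. Multiplication by $H$ splits as $Z+Z^*$, where $Z$ raises the degree of a polynomial in $\xi$. Such Fock space representations are classical, and they were recently applied to matrix concentration in \cite{BKNPW}. Following \cite{FS,Sod}, we probe the edge with Chebyshev polynomials of degree $N^{1/3}$.

In \cite{FS,Sod,LZ} these polynomials are expanded into diagrams whose weights are products of transition probabilities. For a general covariance the weights are tensor networks of no definite sign. We therefore estimate operators instead of individual diagrams. Up to degree $N^{1/3}$ the operator $Z$ is almost an isometry, and we expand in the defect $K=Z^*Z-1$. This defect depends on the model and may be much larger than $N^{-2/3}$. However, after conjugation by $Z^s$, with $s$ a mixing time, it has size $N^{-2/3}$ and factorizes into an operator that cuts a power of $Z$ in two and one that joins two powers. The rules for cutting and joining do not involve the matrices $A_a$. Hence all edge moments agree with those of the GOE.

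Section~\ref{sec:comm} proves these rules, Section~\ref{sec:cheb} sums the expansion, and Section~\ref{sec:comp} compares with the GOE. In Section~\ref{sec:concl} we pass to the limit and use the usual reduction of the deformed spectrum to the matrix $V^*(E-H)^{-1}V$, as in \cite{KY1,KY2}.

\section{Formulation of results}

\subsection{The setup}

All matrices are real. We write $\|B\|$ for the operator norm, $\|B\|_2$ for the Hilbert--Schmidt norm, and $\tr=N^{-1}\Tr$. Let
\[
H=\sum_{a=1}^mX_a,\qquad S(B):=\E\,HBH,
\]
where the $X_a$ are independent symmetric $N\times N$ random matrices and $X_a$ has the same law as $-X_a$. All quantities may depend on $N$ unless they are called fixed or constant.

\begin{definition}
We call $H$ \emph{admissible} if, for some $v>0$ and $\gamma\in(0,1]$, the following hold.
\begin{enumerate}
\item[(A1)] $\operatorname{Var}\Tr(BH)\le v^2\|B\|_2^2$ for all $B$, and $\|X_a\|_2\le v$ almost surely.
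\item[(A2)] $\|\E H^2-1\|\le v$ and $|\tr\E H^2-1|\le v^2$.
\item[(A3)] $|\Tr B^*S(B)|\le(1-\gamma)\|B\|_2^2$ for all traceless $B$, symmetric or not.
\item[(A4)] $v\le N^{-1/3}(\gamma/\log N)^{C_0}$.
\end{enumerate}
Here $C_0$ is a large absolute constant. If $H$ is centred Gaussian, the bound on $\|X_a\|_2$ is not required.
\end{definition}

Fix $r\in\mathbb N$. Let $V$ be a deterministic $N\times r$ matrix with $V^*V=1$, and let $D=\operatorname{diag}(d_1,\dots,d_r)$ be deterministic with nonzero entries $d_1\ge\dots\ge d_r$. We denote the eigenvalues of $H$ and of $\widetilde H:=H+VDV^*$ by $\lambda_1\ge\lambda_2\ge\cdots$ and $\mu_1\ge\mu_2\ge\cdots$, and their unit eigenvectors by $\mathbf u_i$ and $\tilde{\mathbf u}_i$.

\subsection{Heuristics and examples}

An outlier with $d$ close to $1$ has squared overlap of order $d-1$ with the deformation. The matrix $V^*HV$, which can be of size $v$, therefore moves it by up to $v(d-1)$. In the critical window this is negligible against $N^{-2/3}$ exactly when $v\ll N^{-1/3}$. The same condition makes the model-dependent shift of the edge, of order $v^2$, negligible.

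\begin{remark}[Optimality]
Let the entries $h_{ij}$, $i\le j$, be independent, equal to $\pm1/q$ with probability $q^2/(2N)$ each and to $0$ otherwise. Then (A1)--(A3) hold with $v=2/q$ and $\gamma=1/2$. For $q=N^{1/3}$ the largest eigenvalue has Tracy--Widom fluctuations around $2+(1+o(1))N^{-2/3}$ \cite{LS}. So Theorem~\ref{thm:edge} fails when $v$ is of order $N^{-1/3}$.
\end{remark}

\begin{remark}[Examples]
(i) Let $H$ be centred Gaussian with $\E H^2=1$, and suppose its covariance dominates $c>0$ times that of the GOE. Then (A3) holds with $\gamma=c/2$. So $H$ is admissible once $\|\mathrm{Cov}(H)\|\le N^{-2/3}(\log N)^{-C}$, whatever its correlations.

(ii) Let $N$ be a power of two and $H=m^{-1/2}\sum_a\xi_aP_a$, where the $P_a$ are distinct real symmetric Pauli strings and the $\xi_a$ are independent signs. Then $\E H^2=1$ and $v^2=N/m$. Pauli strings diagonalize $S$. Thus (A3) says that each nontrivial string anticommutes with a fraction of the $P_a$ lying in $[\gamma/2,1-\gamma/2]$. For fixed $\gamma$, every such deterministic family with $m\ge N^{5/3}(\log N)^C$ is admissible.
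\end{remark}

\subsection{The undeformed matrix}

Let $\alpha_1>\alpha_2>\cdots$ be the Airy$_1$ point process, that is, the joint limit in law of $N^{2/3}(\lambda_i-2)$ for the GOE \cite{TW,RRV}. Let $g_1,g_2,\dots$ be independent standard Gaussian vectors in $\R^r$, independent of $(\alpha_i)$.

\begin{theorem}\label{thm:edge}
Let $H$ be admissible. For every fixed $k$,
\[
\bigl(N^{2/3}(\lambda_i-2),\ NV^*\mathbf u_i\mathbf u_i^*V\bigr)_{i\le k}\ \Longrightarrow\ (\alpha_i,\ g_ig_i^*)_{i\le k}.
\]
\end{theorem}

\subsection{The deformed matrix}

We shall see that the limit in probability
\begin{equation}\label{defM}
M(\zeta):=\lim_{\zeta'\to\infty}\Bigl[\sum_ig_ig_i^*\Bigl(\frac1{\zeta-\alpha_i}-\frac1{\zeta'-\alpha_i}\Bigr)-\sqrt{\zeta'}\Bigr]
\end{equation}
exists. For $r=1$ it is a form of the Airy--Green function of \cite{BGS}. We write $B_{[\pi]}=(B_{ij})_{i,j\in\pi}$, and $n_+(B)$ for the number of positive eigenvalues of $B$.

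\begin{theorem}\label{thm:bbp}
Let $H$ be admissible, and suppose that $N^{1/3}(d_i-1)\to w_i\in[-\infty,\infty]$ for each $i$. Set $\pi:=\{i:w_i\in\R\}$ and $k_+:=\#\{i:w_i=+\infty\}$.
\begin{enumerate}
\item[(i)] For every fixed $k$, jointly with the convergence in Theorem~\ref{thm:edge},
\[
\bigl(N^{2/3}(\mu_{k_++j}-2)\bigr)_{j\le k}\ \Longrightarrow\ (\Lambda_j)_{j\le k}.
\]
Here $\Lambda_1\ge\Lambda_2\ge\cdots$ are determined by the identity, for almost every $\zeta$,
\begin{equation}\label{defLambda}
\#\{j:\Lambda_j>\zeta\}=\#\{i:\alpha_i>\zeta\}+n_+\bigl(M_{[\pi]}(\zeta)+\operatorname{diag}(w_i)_{i\in\pi}\bigr).
\end{equation}
\item[(ii)] If $r=1$ and $w_1\in\R$, then jointly with (i)
\[
N^{1/3}\langle V,\tilde{\mathbf u}_j\rangle^2\ \Longrightarrow\ \Bigl(\sum_i\frac{g_i^2}{(\Lambda_j-\alpha_i)^2}\Bigr)^{-1}.
\]
\item[(iii)] If $j\le k_+$, then $N^{2/3}(\mu_j-2)\to\infty$ in probability. If moreover $d_j$ is bounded, then for an absolute constant $C<C_0$,
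\[
\mu_j=d_j+d_j^{-1}+O_{\mathbb P}\Bigl(N^{-1/2}(d_j-1)^{1/2}+(\gamma^{-1}\log N)^Cv\,(d_j-1)\Bigr).
\]
\end{enumerate}
\end{theorem}

The GOE is admissible, so the law of $(\Lambda_j)$ is the one identified by Bloemendal and Vir\'ag \cite{BV2}. It depends neither on the law of $H$ nor on $V$. Thus the nonuniversality of the outliers disappears in the critical window. For earlier results on critical eigenvectors see \cite{BW,BWZ}.

\section{Tools}

\subsection{Reduction to random signs}

A \emph{sign series} is a matrix $H=\sum_a\xi_aA_a$ satisfying (A1)--(A3), where the $A_a$ are deterministic and the $\xi_a$ are independent uniform signs.

It suffices to treat sign series. First, a Gaussian $H$ is a series with at most $N^2$ standard Gaussian coefficients and $\|A_a\|_2\le v$. Truncating the coefficients at $\log N$ changes $H$ with probability $o(1)$ and the covariance by a factor $1-O(N^{-10})$. So we may assume all of (A1), at the cost of a factor $\log N$ in $v$. Taking the trace of the covariance gives $v^2\ge1/N$.

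Next, $H$ has the law of $\sum_a\xi_aX_a$, and we condition on $A_a:=X_a$. The matrix Bernstein inequality \cite{Tro} states that a sum of independent centred symmetric $d\times d$ matrices, with norms at most $R$ and matrix variance at most $\sigma^2$, has norm above $x$ with probability at most $2d\exp(-x^2/(2\sigma^2+2Rx/3))$. Hence, with probability $1-o(1)$, the sums $\sum X_a^2$ and $\sum X_a\otimes X_a$ are within $v\log N$ of their means, and the conditional covariance has norm at most $Cv^2\log N$. Moreover $\operatorname{Var}\tr\sum X_a^2\le2v^2/N\le2v^4$. So with probability $1-o(1)$ we obtain a sign series with parameters $v(\log N)^2$ and $\gamma/2$.

From now on $H$ is a sign series with $v^2\ge2/N$ and $\gamma\le1/2$. We set
\[
n:=N^{1/3},\qquad t:=\lceil30\gamma^{-1}\log N\rceil,\qquad s:=2t,\qquad\Delta:=S(1)-1.
\]
Let $T$ be fixed and let $h$ be an integer with $t\le h\le Tn$. Our control parameters are
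\[
\eps:=v^2h,\qquad\rho:=\sqrt{h/N},\qquad\tau:=h\rho=(h/n)^{3/2}.
\]
Estimates hold for large $N$, depending on $T$, and are uniform in the matrices $A_a$ and in their number. In Sections 3--5, constants $C$ and $O(\cdot)$ do not depend on $T$. We write $O_t(x)$ for a quantity of norm at most $C_Tt^Cx$ with $C$ absolute. By (A4) with $C_0$ large,
\begin{equation}\label{small}
O_t(vn)=o(1),\qquad\eps\le v\le\sqrt\eps,\qquad O_t(v\sqrt\eps)=o(N^{-1/2}).
\end{equation}

\subsection{Legs}

We call a tensor factor $\R^N$ a \emph{leg}, and write $B_i$ or $(B)_i$ for the matrix $B$ acting on leg $i$. Operators act as the identity on all factors not mentioned, which does not change their norms. Put $\ket B:=\sum B_{ij}e_i\otimes e_j$ and $\Omega:=\ket1$, so that $B_1B'_2\ket F=\ket{BFB'^*}$. A vector also denotes the operator of tensoring with it, which creates new legs. On legs $i,j$ the map $S$ becomes $S_{ij}=\sum_a(A_a)_i(A_a)_j$. We let $\iota_1$ and $\iota_2$ rename leg $3$ as leg $1$ and as leg $2$.

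For a word $\alpha=(a_1,\dots,a_k)$ put $A_\alpha:=A_{a_1}\cdots A_{a_k}$. Define
\[
\cA_k(\psi_\alpha)_\alpha:=\sum_{|\alpha|=k}\ket{A_\alpha}\otimes\psi_\alpha,\qquad\Sigma_k:=\cA_k\cA_k^*=\sum_{|\alpha|=k}\ket{A_\alpha}\bra{A_\alpha}.
\]
Families of vectors carry the $\ell^2$ norm.

\begin{lemma}\label{lem:legs}
Let $1\le k\le3t$, and let $\alpha$ range over words of length $k$.
\begin{enumerate}
\item[(i)] The maps $\psi\mapsto(A_\alpha\psi)_\alpha$ and $S^k$ have norm at most $2$, and $\|\cA_k\|\le2v$.
\item[(ii)] The map $(\psi_\alpha)_\alpha\mapsto(\sum_\alpha A_\alpha BA_b\psi_\alpha)_b$ has norm at most $4v^2\|B\|$.
\item[(iii)] If $k\ge t$, then
\[
\|\Sigma_k\|\le\frac2N,\qquad\|S^k(\Delta)\|=O_t(v^2),\qquad S_{23}^k\Omega_{12}=\frac1N\Omega_{23}\,\iota_1+O_t(v^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\sum A_\alpha^*A_\alpha=S^k(1)\le(1+v)^k$, and $\|S\|\le1+v$ by Cauchy--Schwarz. Also $\|\Sigma_1\|\le v^2$ by (A1), and $\Sigma_{k+1}=\sum_a(A_a)_1\Sigma_k(A_a)_1$.

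(ii) Let $\psi_\alpha$ live on leg $3$. Apply $\cA_k$ to create legs $1,2$, then $B^*$ on leg $2$, then $\cA_1^*$ on legs $2,3$. The composition is the stated map.

(iii) The map $S$ is self-adjoint. In the splitting into scalar and traceless matrices, its off-diagonal block has norm at most $v\le\gamma/2$. By (A2) and (A3), one eigenvalue is $1+O(v)$ and the others have modulus at most $1-\gamma/2$. Hence $S^k=N^{-1}\ket F\bra F+O(N^{-15})$ for a matrix $F$ with $\tr F\ge0$. Since $S$ preserves positivity, $S^k(1)=1+O(tv)$ in operator norm. Thus $F\tr F=1+O(tv)$, and so $\|F-1\|\le Ctv$.

The second and third claims follow, using $|\tr\Delta|\le v^2$ and $N^{-1/2}\le v$. For the first, note that $(\Sigma_k)_{ij,i'j'}=(S^k)_{ii',jj'}$. Therefore $\Sigma_k-N^{-1}F\otimes F$ has Hilbert--Schmidt norm $O(N^{-14})$.
\end{proof}

\subsection{Creation and annihilation}

The monomials $\xi_I=\prod_{a\in I}\xi_a$ form an orthonormal basis of $L^2(\xi)$. We write $\mathbf1=\xi_\varnothing$. Define $z_a\xi_I:=\xi_{I\cup\{a\}}$ for $a\notin I$, and $z_a\xi_I:=0$ otherwise. The $z_a$ commute, and multiplication by $\xi_a$ equals $z_a+z_a^*$. With the unitary $J_a:=1-2z_az_a^*$ and the signs $\sigma_{ab}:=1-2\delta_{ab}$,
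\begin{equation}\label{ccr}
[z_a^*,z_b]=\delta_{ab}J_a,\qquad z_a^*z_b=\delta_{ab}+\sigma_{ab}z_bz_a^*,\qquad J_az_b=\sigma_{ab}z_bJ_a.
\end{equation}
Multiplying the blocks of a block matrix by $\sigma_{ab}$ increases its norm by a factor of at most $3$.

We work on tensor products of legs with $L^2(\xi)$. \emph{Operator norms are taken on vectors of degree at most $h$.} Our operators change the degree by $O(h)$. Each estimate also holds with $h$ replaced by a fixed multiple, so we may compose estimates and take adjoints. Since $\sum_az_az_a^*$ is the degree,
\begin{equation}\label{number}
\psi\mapsto(z_a^*\psi)_a\quad\text{has norm at most }C\sqrt h.
\end{equation}
In particular $\cG\psi:=(A_az_a^*\psi)_a$ satisfies $\|\cG\|\le C\sqrt\eps$.

Multiplication by $H$ on a leg equals $Z+Y$, where
\[
Z:=\sum_aA_az_a,\qquad Y:=Z^*.
\]
By \eqref{ccr}, \eqref{number} and Lemma~\ref{lem:legs}(ii), every deterministic matrix $B$ satisfies
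\begin{equation}\label{YBZ}
YBZ=S(B)+O(\eps\|B\|).
\end{equation}
In particular
\begin{equation}\label{defK}
YZ=1+K,\qquad\|K\|\le Cv,\qquad\|Z^l\|\le2\quad\text{for }l=O(h).
\end{equation}

The \emph{cut} of length $k$ is the operator $\cY_k:=Y_1^k\Omega_{12}$, which creates legs $1,2$. We write $\cY_k^{ij}$ when it creates legs $i,j$. Since $Y$ is a symmetric matrix with commuting entries, $\cY_k=Y_1^pY_2^q\Omega_{12}$ whenever $p+q=k$. Also $\cY_1\psi=\cA_1(z_a^*\psi)_a$. Hence, for $1\le k=O(h)$ and any unit vector $x$,
\begin{equation}\label{cutcrude}
\|\cY_k\|\le C\sqrt\eps,\qquad\|Y^kx\|=\|\bra x_2\,\cY_k\|\le C\sqrt\eps.
\end{equation}

\subsection{Strings}

A \emph{seed} is either a unit vector $E=x$ on one leg, or $E=\Omega/\sqrt N$ on two legs. For a family of vectors $\chi=(\chi_l)_{0\le l\le h}$ set
\[
\cB_E\chi:=\sum_lZ^lE\chi_l,
\]
where $Z$ acts on a leg of $E$. For $E=\Omega/\sqrt N$ both legs give the same result. We say that $\cB_E$ creates a \emph{string}. It is a \emph{ray} with one end in the first case, and an \emph{arc} with two ends in the second. Families are extended by zero outside their range.

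\begin{lemma}\label{lem:strings}
For vectors $\phi_0,\dots,\phi_h$,
\begin{equation}\label{bessel}
\Bigl\|\sum_lZ^l\phi_l\Bigr\|\le C\Bigl(\sum_l\|\phi_l\|^2\Bigr)^{1/2}+C\sum_l\|Y\phi_l\|.
\end{equation}
Let $E$ and $F$ be seeds with a common leg, let $Y$ act on that leg, and let $\mathsf s$ be the left shift on $\ell^2$. Then for $i\le h$,
\begin{equation}\label{stringrules}
\|\cB_E\|\le C,\qquad\cB_E^*\cB_F=1_{\ell^2}\otimes E^*F+O(vh),\qquad Y^i\cB_E=\cB_E\,\mathsf s^i+O(vh).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Psi_j:=\sum_lZ^l\phi_{j+l}=\phi_j+Z\Psi_{j+1}$, and define $\Psi'_j$ from a second family $\phi'$. Then
\begin{align*}
\langle\Psi_j,\Psi'_j\rangle&=\langle\phi_j,\phi'_j\rangle+\langle Y\phi_j,\Psi'_{j+1}\rangle+\langle\Psi_{j+1},Y\phi'_j\rangle+\langle\Psi_{j+1},(1+K)\Psi'_{j+1}\rangle,\\
Y\Psi_j&=\Psi_{j+1}+Y\phi_j+K\Psi_{j+1}.
\end{align*}
Let $b:=\max_j\|\Psi_j\|$. Summing the first identity with $\phi'=\phi$ gives $b^2\le\sum\|\phi_l\|^2+2b\sum\|Y\phi_l\|+Cvh\,b^2$. This proves \eqref{bessel}. For $\phi_l=E\chi_l$, \eqref{cutcrude} gives $\sum\|Y\phi_l\|\le C\sqrt{h\eps}\,\|\chi\|=Cvh\|\chi\|$. Iterating the two identities now yields \eqref{stringrules}.
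\end{proof}

\section{Commutation relations for high powers of $Z$}\label{sec:comm}

We first show that a long cut is as small as it would be for the GOE.

\begin{lemma}\label{lem:cut}
For $t\le k=O(h)$ we have $\|\cY_k\|\le C\rho$.
\end{lemma}

\begin{proof}
It suffices to take $k=t$. Consider the bosonic Fock space of polynomials in variables $z_a$, with orthonormal basis $\prod_az_a^{k_a}/\sqrt{k_a!}$ and $z_a^*=\partial/\partial z_a$. The space $L^2(\xi)$ embeds isometrically as the multilinear polynomials, and the embedding intertwines the operators $z_a^*$. As $\cY_t$ contains only these operators, we may bound it on the bosonic space. There $[z_a^*,z_b]=\delta_{ab}$, and \eqref{number}--\eqref{cutcrude} remain true.

We have $Y_1\Sigma_kZ_1=\Sigma_{k+1}+\mathcal N_k$, where
\[
\mathcal N_k:=\sum_{c,d}\sum_{|\alpha|=k}\ket{A_cA_\alpha}\bra{A_dA_\alpha}\,z_dz_c^*.
\]
Call the input legs $3,4$. Then $\mathcal N_k=(\cY_1^{34})^*\,\mathcal W_k\,\cY_1^{12}$ with $\mathcal W_k:=\sum_\alpha(A_\alpha^*)_2(A_\alpha)_4$. For $k\ge2$, split off the first letter of $\alpha$:
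\[
\mathcal W_k=\sum_a(A_a)_4\sum_{|\beta|=k-1}(A_\beta^*A_a)_2\,(A_\beta)_4.
\]
Lemma~\ref{lem:legs}(i) and (ii) give $\|\mathcal W_k\|\le Cv^2$. Hence
\begin{equation}\label{Nk}
\|\mathcal N_k\|\le Cv^2\eps\qquad(k\ge2).
\end{equation}

To start the iteration we add a letter on both sides. Let $P$ exchange legs $1,2$. Move $z_c^*z_{c'}^*$ to the right in
\[
Y_1Y_2\Sigma_1Z_1Z_2=\sum\ket{A_cA_aA_{c'}}\bra{A_dA_aA_{d'}}\,z_c^*z_{c'}^*z_dz_{d'}.
\]
The terms with a contraction sum to $(\Sigma_3+\mathcal N_2+P\mathcal N_2P)(1+P)$. The term with none is $(\cY_1^{35})^*(\cY_1^{64})^*(\Sigma_1)_{56}\,\cY_1^{15}\cY_1^{62}=O(v^2\eps^2)$. Since $P$ commutes with $\Sigma_3\ge0$, we get
\[
Y_1Y_2\Sigma_1Z_1Z_2\le2\Sigma_3+Cv^2\eps.
\]
Multiply by $Y_1^{t-3}$ on the left and $Z_1^{t-3}$ on the right, and use \eqref{Nk}, Lemma~\ref{lem:legs}(iii) and \eqref{small}. This gives
\[
\|Y_1^{t-2}Y_2\cA_1\|^2\le2\|\Sigma_t\|+Ctv^2\eps\le C/N.
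\]
As $\cY_t\psi=Y_1^{t-2}Y_2\cA_1(z_a^*\psi)_a$, the claim follows from \eqref{number}.
\end{proof}

Next we commute a cut through $Z$ acting on a third leg. Define
\[
\cC_k:=[\cY_k,Z_3],\qquad\cQ:=\frac1N(\Omega_{23}\,\iota_1+\Omega_{13}\,\iota_2).
\]

\begin{lemma}\label{lem:ladder}
For $1\le k\le s+1$,
\begin{gather}
\cC_k=O_t(v),\qquad Y_3\,\cC_k=O_t(v\eps),\label{Ca}\\
\cC_{s+1}Z_3^s=\cQ+O_t(v\sqrt\eps),\label{Cb}\\
\|\cC_{s+1}Z_3^t\|+\|Y_1^s\,\cC_1Z_3^t\|\le CN^{-1/2}.\label{Cc}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{ccr}, $[Y_1,Z_3]=\hat S_{13}:=\sum_a(A_a)_1(A_a)_3J_a$. Therefore
\begin{equation}\label{Cexp}
\cC_k=\sum_{p+q=k-1}Y_1^p\,\hat S_{13}\,\cY_q.
\end{equation}
We need three groups of elementary bounds. First, $\hat S_{13}-S_{13}=-2\cG_1^*\cG_3$ and $(A_a)_1\Omega_{12}=\ket{A_a}$. Lemma~\ref{lem:legs}(i) then gives
\begin{equation}\label{e1}
\hat S_{13}-S_{13}=O(\eps),\qquad(\hat S_{13}-S_{13})\Omega_{12}=O(v\sqrt\eps),\qquad S_{13}\Omega_{12}=S_{23}\Omega_{12}=O(v).
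\end{equation}
Second, $\hat S_{13}Z_3=\sum_bz_b\sum_a\sigma_{ab}(A_aA_b)_3(A_a)_1J_a$. Read from the right, this is a composition of the maps in Lemma~\ref{lem:legs}(i), in Lemma~\ref{lem:legs}(ii), and the adjoint of \eqref{number}. The same holds without $J_a$ and $\sigma_{ab}$. A factor $\Omega_{12}^*$ on the left turns $(A_a)_1$ into $\bra{A_a}$ and gains a factor $v$. By symmetry in the legs, for $j=1,3$,
\begin{equation}\label{e2}
\|\hat S_{13}Z_j\|+\|S_{13}Z_j\|\le Cv\sqrt\eps,\qquad\|Y_3\hat S_{13}\Omega_{12}\|\le Cv^2\sqrt\eps.
\end{equation}
Third, in the same way,
\begin{equation}\label{e3}
S_{23}S_{13}=\sum_b(A_b)_1\sum_a(A_aA_b)_3(A_a)_2=O(v^2).
\end{equation}

The second bound in \eqref{Ca} follows from \eqref{Cexp}, \eqref{e2} and \eqref{cutcrude}. Put
\[
\cT_k:=S_{23}\cY_k=Y_1^kS_{23}\Omega_{12}=O(v),
\]
and let $\cT'_k$ be the same operator with legs $1,2$ exchanged. In \eqref{Cexp} the terms with $p,q\ge1$ are $O(v\eps)$ by \eqref{e2}. Apply \eqref{e1} to the remaining terms and use $\eps\le v$. We find
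\begin{equation}\label{CT}
\cC_1=\cT_0+O(v\sqrt\eps),\qquad\cC_k=\cT_{k-1}+\cT'_{k-1}+O_t(v\sqrt\eps)\quad(k\ge2).
\end{equation}
This completes \eqref{Ca}. By \eqref{e2}, \eqref{e3} and \eqref{CT}, for $k\ge1$,
\[
\cT_kZ_3=S_{23}Z_3\cY_k+S_{23}\cC_k=S_{23}\cT_{k-1}+O_t(v\sqrt\eps).
\]
Iterating and using Lemma~\ref{lem:legs}(iii), we get for $t\le k\le s$
\[
\cT_kZ_3^k=S_{23}^{k+1}\Omega_{12}+O_t(v\sqrt\eps)=N^{-1}\Omega_{23}\,\iota_1+O_t(v\sqrt\eps).
\]
The case $k=s$ gives \eqref{Cb}. The case $k=t$ gives $\cT_sZ_3^t=Y_1^t\cT_tZ_3^t=O(N^{-1/2})$, and \eqref{Cc} follows from \eqref{CT} and \eqref{small}.
\end{proof}

The next proposition is the main result of this section.

\begin{proposition}\label{prop:rules}
\begin{enumerate}
\item[(i)] Let $E$ be a seed containing leg $3$. Then
\[
[\cY_{s+1},\cB_E]\chi=\sum_{i,j\ge0}Z_3^j\,\cQ\,Z_3^iE\chi_{i+j+s+1}+O_t(v)\|\chi\|.
\]
\item[(ii)] $[\cY_{s+1}^{12},(\cY_{s+1}^{34})^*]=O_t(v\rho+v^2)$.
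\item[(iii)] Calling the input leg $3$ and the output leg $1$,
\[
Y^sKZ^s=(\cY_{s+1}^{23})^*\,\cY_{s+1}^{12}+O_t(v\rho+v^2).
\]
\item[(iv)] For $l<s$ and any unit vector $x$, $Y^sKZ^lx=O_t(\sqrt\eps\,(\rho+v))$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The left-hand side equals $\sum_{i,j}Z_3^j\,\cC_{s+1}Z_3^iE\chi_{i+j+1}$. For each $i<s$, \eqref{bessel} and \eqref{Ca} bound the sum over $j$ by $O_t(v+v\eps\sqrt h)\|\chi\|=O_t(v)\|\chi\|$. The other terms sum to $\sum_jZ_3^j\,\cC_{s+1}Z_3^s\,\Psi_{j+s+1}$, where $\Psi_j:=\cB_E\mathsf s^j\chi=O(\|\chi\|)$.

Put $\mathcal R:=\cC_{s+1}Z_3^s-\cQ=O_t(v\sqrt\eps)$. Since $\|Y_3\cQ\|\le C\sqrt\eps/N\le Cv\eps$, we have $Y_3\mathcal R=O_t(v\eps)$. By \eqref{bessel}, the contribution of $\mathcal R$ is $O_t(v\sqrt{h\eps}+vh\eps)\|\chi\|=O_t(v)\|\chi\|$.

(ii) Since $(\cY_{s+1}^{34})^*=(\cY_1^{34})^*Z_3^s$, the commutator equals
\[
\Omega_{34}^*\,\cC_{s+1}Z_3^s+\sum_{l=1}^s(\cY_l^{34})^*\,\cC_{s+1}Z_3^{s-l}.
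\]
We use the following dichotomy. If $l\ge t$, the summand is $O_t(\rho v)$ by Lemma~\ref{lem:cut} and \eqref{Ca}. If $l<t$, then $s-l\ge t$, and the summand is $O(\sqrt\eps N^{-1/2})=O(v\rho)$ by \eqref{cutcrude} and \eqref{Cc}.

For the first term we use \eqref{Cexp}. For $q=0$ we have $\Omega_{34}^*\hat S_{13}\Omega_{12}=\sum_a\ket{A_a}\bra{A_a}J_a=O(v^2)$. For $q\ge1$, \eqref{e1} gives $\Omega_{34}^*\hat S_{13}\cY_q=Y_2^q\Sigma_1+O(v\eps)=O(v^2)$.

(iii) By \eqref{ccr},
\[
K=\Delta-2\cG^*\cG+K_0,\qquad K_0:=\sum_{a,b}A_aA_b\,z_bz_a^*=(\cY_1^{23})^*\cY_1^{12}.
\]
By \eqref{YBZ} and Lemma~\ref{lem:legs}(iii), $Y^s\Delta Z^s=S^s(\Delta)+O_t(v\eps)=O_t(v^2)$. Next,
\[
A_az_a^*Z^s=A_aZ^sz_a^*+\sum_{j<s}A_aZ^jA_aJ_aZ^{s-1-j}.
\]
Here $\|A_a\|\le v$, and $A_aZ^s=(\cY_s^{23})^*\ket{A_a}_{12}=O(v\rho)$. Summing squares over $a$ gives
\begin{equation}\label{GZ}
\|\cG Z^s\|\le Cv\rho\sqrt h+Csv=O_t(v).
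\end{equation}
So $\cG^*\cG$ contributes $O_t(v^2)$.

It remains to treat $K_0$. Below, starred operators refer to cuts on legs $2,3$, so that $[Y_1,\cY_l^*]=\cC_l^*$ with leg $1$ as the third leg. We have
\begin{align}
K_0Z^s&=\cY_{s+1}^*\cY_1+\sum_{l=1}^s\cY_l^*\,\cC_1Z_3^{s-l},\label{K0Z}\\
Y_1^s\cY_l^*&=\cY_l^*Y_1^s+\sum_{j=1}^sY_1^{s-j}\,\cC_l^*\,Y_1^{j-1}.\label{Ycap}
\end{align}
Applying $Y_1^s$ to the first term of \eqref{K0Z} gives $\cY_{s+1}^*\cY_{s+1}+\sum_jY_1^{s-j}\cC_{s+1}^*\cY_j$. The last sum is $O_t(v\rho)$ by the dichotomy. Applying $Y_1^s$ to the $l$th summand of \eqref{K0Z} gives $\cY_l^*\,Y_1^s\cC_1Z_3^{s-l}+O_t(v^2)$ by \eqref{Ca}. This is $O_t(v\rho+v^2)$, again by the dichotomy.

(iv) By \eqref{Ycap} with $l=1$, $Y^sK_0=\cY_1^*\cY_{s+1}+O_t(v\sqrt\eps)=O_t(\sqrt\eps(\rho+v))$. By \eqref{GZ}, $Y^s\cG^*\cG=O_t(v\sqrt\eps)$. Finally $Y^s\Delta Z^lx=Y^{s-l}S^l(\Delta)x+O_t(v\eps)=O_t(v\sqrt\eps)$, by \eqref{YBZ} and \eqref{cutcrude}.
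\end{proof}

\section{The Chebyshev expansion}\label{sec:cheb}

Define the Chebyshev polynomials by $\sum_ku^kU_k(\lambda)=(1-u\lambda+u^2)^{-1}$. They are orthonormal for the semicircle law $\varrho$, and $U_k(2\cos\vartheta)=\sin((k+1)\vartheta)/\sin\vartheta$. Let
\[
\cP_h:=\Bigl\{f=h^{-1/2}\sum_{k=0}^hc_kU_k\ :\ |c_k|\le1\Bigr\}.
\]
For a unit vector $x$ we regard $f(H)x$ as an operator creating one leg.

By \eqref{defK}, $1-uH+u^2=(1-uY)(1-uZ)-u^2K$. Inverting this as a formal power series in $u$ gives the finite expansion $f(H)x=\sum_{q\ge0}I_q$. Here $I_0:=\Phi_0$ and
\begin{align}
I_q&:=\sum_{l_1,i_1,\dots,l_q,i_q\ge0}Z^{l_1}(Y^{i_1}KZ^{l_2})\cdots(Y^{i_{q-1}}KZ^{l_q})\,Y^{i_q}K\Phi_j,\label{Iq}\\
\Phi_j&:=h^{-1/2}\sum_{l,i\ge0}c_{j+l+i}Z^lY^ix,\notag
\end{align}
where in \eqref{Iq} we set $j=2q+\sum_\nu(l_\nu+i_\nu)$. Only $j\le h$ contributes.

\begin{proposition}\label{prop:apriori}
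For $f\in\cP_h$ and $q\ge1$ we have $\|I_q\|\le2^{-q}\bigl(C\tau e^{C\tau}+O_t(vh)\bigr)$. Moreover
\begin{equation}\label{apriori}
f(H)x=h^{-1/2}\cB_xc+O(\tau e^{C\tau})+O_t(vh).
\end{equation}
\end{proposition}

\begin{proof}
Let $i>s$. For each $0\le p<i-s$ we have $Y^ix=\bra x_2\,Y_2^pY_1^{i-s-1-p}\cY_{s+1}$. Averaging over $p$ gives
\begin{equation}\label{Yx}
Y^ix=\frac1{i-s}\sum_{p<i-s}Y_1^{i-s-1-p}\,(\cB_x^*\cY_{s+1})_p,
\end{equation}
where $\cB_x^*$ acts on leg $2$. So $\|Y^ix\|\le C\rho/\sqrt{i-s}$. Together with \eqref{cutcrude},
\[
\sum_{i=1}^h\|Y^ix\|\le C\rho\sqrt h+Cs\sqrt\eps.
\]
This has two consequences:
\begin{align}
\Phi_j&=h^{-1/2}\cB_x\mathsf s^jc+O(\tau)+O_t(vh),\label{Phi1}\\
\Phi_j&=Z^s\Phi_{j+s}+h^{-1/2}\sum_{l<s}c_{j+l}Z^lx+O_t(\rho+v).\notag
\end{align}
The second, with Proposition~\ref{prop:rules}(iv) and $\|K\|\le Cv$, gives
\begin{equation}\label{Phi2}
Y^iK\Phi_j=Y^iKZ^s\Phi_{j+s}+O_t(v\rho+v^2)\qquad(i\ge s).
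\end{equation}

By Proposition~\ref{prop:rules}(iii) and Lemma~\ref{lem:cut}, $\|Y^iKZ^l\|\le C\rho^2+O_t(v\rho+v^2)$ if $i,l\ge s$. For the $O(sh)$ other pairs we use the bound $Cv$. Hence, for $1\le\theta\le Ch$,
\[
\sum_{i,l\le h}e^{-\theta(i+l)/h}\|Y^iKZ^l\|\le b:=C\tau^2/\theta^2+O_t(vh).
\]
By \eqref{Phi1} and \eqref{Phi2}, the same weighted sum of $\|Z^l\|\sup_j\|Y^iK\Phi_j\|$ is at most $C(1+\tau)b$. Inserting the factor $e^{\theta(1-j/h)}\ge1$ in \eqref{Iq}, we get $\|I_q\|\le Ce^\theta(1+\tau)b^q$. Choose $\theta=1+C'\tau$ with $C'$ so large that $b\le1/2$. This gives the bound on $I_q$, and \eqref{apriori} follows from \eqref{Phi1}.
\end{proof}

We record two probabilistic consequences. Applying $f(H)x$ to $\mathbf1$ on $p$ different legs produces the random vector $(f(H)x)^{\otimes p}$. Use \eqref{apriori} with $ph$ in place of $h$. For $f\in\cP_h$ this gives
\begin{equation}\label{moments}
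\bigl(\E|f(H)x|^{2p}\bigr)^{1/2p}\le C_pe^{C_p\tau}.
\end{equation}
Next, let $f,g\in\cP_h$ with $1\le h\le3n$, and let $x,y$ be unit vectors. Apply the operator $(f(H)x)^*g(H)y$ to $\mathbf1$, and use \eqref{apriori} and \eqref{stringrules}. This gives
\begin{equation}\label{meso}
\Bigl\|\langle f(H)x,g(H)y\rangle-\langle x,y\rangle\int fg\,d\varrho\Bigr\|_{L^2}\le C(h/n)^{3/2}+O_t(vh).
\end{equation}
The case $h<t$ follows from the case $h=t$, because $N^{-1/2}\le v$.

\section{Comparison with the GOE}\label{sec:comp}

Let $H_0$ be the GOE normalized by $\E H_0^2=1$.

\begin{proposition}\label{prop:compare}
Fix $p$ and $T$. Uniformly in $f_j,g_j\in\cP_{\lfloor Tn\rfloor}$ and in unit vectors $x_j,y_j$,
\[
\E\prod_{j=1}^p\langle f_j(H)x_j,g_j(H)y_j\rangle=\E\prod_{j=1}^p\langle f_j(H_0)x_j,g_j(H_0)y_j\rangle+o(1).
\]
\end{proposition}

In this section $h$ is always a sufficiently large fixed multiple of $n$, and constants may depend on that multiple. By \eqref{small}, the errors $O_t(vh)$ and $n^2O_t(v\rho+v^2)$ are $o(1)$. By Lemma~\ref{lem:cut}, the \emph{join}
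\[
\cE:=n\,\cY_{s+1}^*=n\,\Omega^*Z^{s+1}
\]
is bounded. It removes two legs.

A \emph{pattern} consists of a list of strings, a set of disjoint pairs of their ends, called joined, and a numbering of the remaining ends, called legs. Its rays carry seeds among the $x_j,y_j$. Given a pattern and an array $\chi$ indexed by the lengths of its strings, define
\begin{equation}\label{defJ}
\cJ\chi:=\cE\cdots\cE\ \cB\cdots\cB\,(\chi\otimes\mathbf1),
\end{equation}
with one $\cB$ for each string and one $\cE$ for each joined pair. All factors are polynomials in the commuting operators $z_a$.

Joining an end of an arc to an end of a different string, with seed $E$, merges the two strings:
\begin{equation}\label{merge}
\cE_{23}\,(Z^l\Omega_{12}/\sqrt N)\,(Z_3^{l'}E)=n^{-1/2}\,Z_1^{l+l'+s+1}\,\iota_1E.
\end{equation}
The lengths are $O(n)$, so by Cauchy--Schwarz the induced map on arrays is bounded. We may thus reduce any pattern to one in which each join connects two rays, or the two ends of one arc. In such a \emph{reduced} pattern, a string that carries a leg meets no join. Its factor $\cB$ may therefore be written leftmost in \eqref{defJ}.

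Let $\mathcal M_k$ be the direct sum, over reduced patterns with at most $k$ strings and a given number of legs, of the $\ell^2$ spaces of arrays with lengths at most $kn$. Then $\|\cJ\|\le C_k$ on $\mathcal M_k$.

\begin{definition}
Let $W$ be an operator defined for every sign series with the given $v,\gamma$, which raises the degree by $O(n)$. We call $W$ \emph{universal} if for each fixed $k$ it is bounded on vectors of degree at most $kn$, and there are a fixed $k'$ and a bounded map $\hat W:\mathcal M_k\to\mathcal M_{k'}$, \emph{not depending on $(A_a)$}, such that
\[
\|W\cJ-\cJ\hat W\|=o(1).
\]
We allow additional tensor factors $\ell^2$ of dimension $O(n)$ in the domain and range. All bounds are required to be uniform in $N$, in $(A_a)$, and in any vectors, exponents and coefficients on which $W$ depends.
\end{definition}

Universality is preserved by products of boundedly many factors and by perturbations of norm $o(1)$. It is also preserved by direct sums over the index of an $\ell^2$ factor, and by linear combinations with coefficients bounded in $\ell^1$. Permutations of legs are universal, and so are bounded maps on the $\ell^2$ factors that do not depend on $(A_a)$.

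\begin{lemma}\label{lem:univ}
The operators $\cB_E$, $\cB_E^*$, $\cE$, $\cE^*$, and $Z^l$, $Y^l$ for $l=O(n)$, are universal.
\end{lemma}

\begin{proof}
The operator $\cB_E$ adds a string, $Z^l$ shifts a length, and $\cE$ adds a join, after which we reduce using \eqref{merge}. These actions are exact.

For $Y^l$ and $\cB_E^*$, take a leg on which the operator acts, and write the string $\cB_F$ carrying that leg leftmost. Then apply \eqref{stringrules}. For two rays, $E^*F$ is the scalar product of the seeds. For two arcs on the same pair of legs, $E^*F=1$. In every other case $\|E^*F\|\le N^{-1/2}$.

For $\cE^*=n\cY_{s+1}$, commute it to the right in \eqref{defJ}, where it annihilates $\mathbf1$. By Proposition~\ref{prop:rules}(ii), each commutator with a join is $o(1)$. By Proposition~\ref{prop:rules}(i), the commutator with $\cB_E$ is, up to $o(1)$,
\[
\chi\mapsto\sum_{i,j}(Z^j\Omega_{23}/\sqrt N)\,(Z_1^i\,\iota_1E)\ n^{-1/2}\chi_{i+j+s+1}+(1\leftrightarrow2).
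\]
So the string is replaced by two strings, and the map on arrays is bounded. We conclude by reducing the resulting patterns.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
By \eqref{Yx} and Lemma~\ref{lem:univ}, $n\sqrt{i-s}\,Y^ix$ is universal for $i>s$. In $\Phi_j$, the terms with $i=0$ form a ray, and those with $1\le i\le s$ sum to $o(1)$. The others are universal operators with coefficients of total size at most $Ch^{1/2}\sum_{s<i\le h}(n\sqrt{i-s})^{-1}\le C$. So $\Phi_j$ is universal.

Fix $q\ge1$. By the estimates in the proof of Proposition~\ref{prop:apriori}, the terms of \eqref{Iq} with an exponent smaller than $s$ sum to $o(1)$. In the other terms we use \eqref{Phi2} and Proposition~\ref{prop:rules}(iii), which gives
\[
Y^iKZ^l=n^{-2}\bigl(Y^{i-s}\,\cE_{23}\,\cE_{12}^*\,Z^{l-s}+o(1)\bigr).
\]
There are $O(n^{2q})$ terms, each with $q$ such factors. Hence $I_q$ is universal.

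The left-hand side of the proposition is the scalar product of $\prod_jf_j(H)x_j\,\mathbf1$ and $\prod_jg_j(H)y_j\,\mathbf1$, where the $j$th factors create leg $j$. Truncate each expansion at $q\le Q$. By Proposition~\ref{prop:apriori}, these vectors are within $C2^{-Q}+o(1)$ of vectors $\cJ\chi$ and $\cJ\chi'$, with bounded arrays $\chi,\chi'$ not depending on $(A_a)$.

To compute $\langle\cJ\chi,\cJ\chi'\rangle$, apply the adjoints of the factors in \eqref{defJ} to $\cJ\chi'$ and project onto $\mathbf1$. These adjoints are universal. A nonempty pattern without legs contains a join, so it has positive degree and is orthogonal to $\mathbf1$. Thus $\langle\cJ\chi,\cJ\chi'\rangle$ is independent of $(A_a)$ up to $o(1)$. Letting $N\to\infty$ and then $Q\to\infty$, we see that the moments of any two sign series with parameters $v,\gamma$ differ by $o(1)$.

Finally, write $H_0$ as a Gaussian series, and replace each Gaussian coefficient by a normalized sum of $M$ independent signs. The result has $S(B)=(\Tr B+B^*)/(N+1)$ and covariance of norm $2/(N+1)$. So it is a sign series with parameters $v,\gamma$. Our estimates are uniform in $M$, and its moments tend to those of $H_0$ as $M\to\infty$.
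\end{proof}

\section{Conclusion of the proof of Theorems \ref{thm:edge} and \ref{thm:bbp}}\label{sec:concl}

\subsection{The spectral measures at the edge}

Put $a_i:=n^2(\lambda_i-2)$ and
\[
\nu_N:=\sum_i\delta_{a_i},\qquad\omega_N:=N\sum_iV^*\mathbf u_i\mathbf u_i^*V\,\delta_{a_i}.
\]
Let $\sigma_N$ stand for $\nu_N$, or for $e^*\omega_Ne$ with a unit vector $e\in\R^r$. Regard a polynomial in $\lambda$ as a function of $a=n^2(\lambda-2)$. In the second case $N^{-1}\int fg\,d\sigma_N=\langle f(H)x,g(H)x\rangle$ with $x=Ve$. In the first case it is the average of this quantity over $x=e_1,\dots,e_N$. So \eqref{moments} and Proposition~\ref{prop:compare} apply to these integrals.

\emph{Step 1: tightness.} Take $f=h^{-1/2}\sum_{k<h}U_k$ with $t\le h\le n$. Then $f\ge ch^{3/2}$ on $[2-h^{-2},\infty)$. By \eqref{moments},
\begin{equation}\label{mass}
\E\,\sigma_N([-L,\infty))\le CL^{3/2}\qquad(1\le L\le n^2/t^2).
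\end{equation}
For $h=\lfloor n\rfloor$ we also have $f^2/N\ge ca^2$ for $a\ge0$. Hence
\begin{equation}\label{top}
\mathbb P(a_1>L)\le CL^{-2}.
\end{equation}
Thus $(\nu_N,\omega_N)$ is tight for the vague topology, and no mass escapes to $+\infty$. Let $(\nu,\omega)$ be a subsequential limit in law, and let $\sigma$ be the corresponding limit of $\sigma_N$.

\emph{Step 2: moments of the limit.} For $c\in C_c^\infty((0,T))$ with $T\ge1$, put $f_c:=n^{-1/2}\sum_kc\bigl((k+1)/n\bigr)U_k$. Locally uniformly in $a$,
\[
N^{-1/2}f_c\to F_c(a):=\int_0^\infty c(y)\,\frac{\sinh(y\sqrt a)}{\sqrt a}\,dy.
\]
Since $\lambda U_k=U_{k+1}+U_{k-1}$, the polynomial $af_c$ has the same form as $f_c$, with $c$ replaced by its second difference quotient. By \eqref{moments}, $N^{-1}\int(1+a^2)f_c^2\,d\sigma_N$ is therefore bounded in every $L^p$. This controls the region of large $|a|$ and gives uniform integrability.

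It follows that the mixed moments of the variables $N^{-1}\int f_cf_{c'}\,d\sigma_N$ converge to those of $\int F_cF_{c'}\,d\sigma$. By Proposition~\ref{prop:compare}, the latter are the same as for the GOE. By \eqref{moments},
\begin{equation}\label{Fbound}
\Bigl(\E\Bigl(\int F_c^2\,d\sigma\Bigr)^p\Bigr)^{1/2p}\le C_pe^{C_pT^{3/2}}\|c\|_\infty.
\end{equation}

\emph{Step 3: identification.} We use Laplace transforms, as in \cite{Sos}. For $\theta>0$, the function $c(y)=(4\pi\theta^3)^{-1/2}ye^{-y^2/4\theta}$ has $F_c(a)=e^{\theta a}$. Split it with a smooth dyadic partition of unity on $(0,\infty)$. The bounds \eqref{Fbound} for the pieces are summable. So the mixed moments of the variables $\int e^{2\theta a}\,d\sigma$ are finite and agree with those for the GOE. By uniqueness of Laplace transforms, all mixed moment measures agree.

For the GOE the eigenvectors are Haar distributed and independent of the eigenvalues. Its limit is therefore
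\begin{equation}\label{limit}
\nu=\sum_i\delta_{\alpha_i},\qquad\omega=\sum_ig_ig_i^*\,\delta_{\alpha_i}.
\end{equation}
Every second point of the union of two independent Airy$_1$ processes forms the determinantal Airy$_2$ process \cite{FR}. Hence $\nu([-L,\infty))$ has all exponential moments, and the masses of $\omega$ on bounded sets have a finite exponential moment. So the law \eqref{limit} is determined by its moment measures. We conclude that $(\nu_N,\omega_N)$ converges in law to \eqref{limit}. Since $\nu$ is simple, this and \eqref{top} prove Theorem~\ref{thm:edge}.

\subsection{The resolvent}

Let $R(E):=(E-H)^{-1}$. The measure $\omega_N$ near the edge determines $V^*R(E)V$ only up to a constant, which comes from the bulk. The next lemma fixes this constant.

\begin{lemma}\label{lem:res}
Let $0<u\le1-1/n$, $E=u+1/u$ and $\Xi:=\{\lambda_1-2\le(E-2)/2\}$. For unit vectors $x,y$,
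\[
\E\,\mathbf 1_\Xi\bigl|\langle x,R(E)y\rangle-u\langle x,y\rangle\bigr|\le\frac C{\sqrt{N(1-u)}}+O_t(v).
\]
\end{lemma}

\begin{proof}
Put $L:=1/(1-u)\le n$. Let $\phi$ be a smooth cutoff, equal to $1$ on $[0,1/3]$ and to $0$ on $[2/3,\infty)$. Set $\phi_k:=\phi(k/n)$ and $p:=\sum_k\phi_ku^{k+1}U_k$. Then $(E-\lambda)p=1+\sum_{k\ge1}b_kU_k$, where
\[
b_k=u^k(\phi_k-\phi_{k-1})-u^{k+2}(\phi_{k+1}-\phi_k)=O\bigl(u^{n/4}/(Ln)\bigr).
\]
On $\Xi$ we have $\|R(E)\|\le2L^2$. So \eqref{moments} gives
\[
\bigl(\E\,\mathbf 1_\Xi|R(E)x-p(H)x|^2\bigr)^{1/2}\le Cu^{n/4}Ln^{-1/2}\le Cu\sqrt L\,(L/n)^{3/2}.
\]
Split $p$ into blocks of $\lceil L\rceil$ consecutive terms. The $j$th block has degree less than $j\lceil L\rceil$ and coefficients at most $ue^{1-j}$. Apply \eqref{meso} to each pair of blocks and sum. Since $\int p^2d\varrho=u^2/(1-u^2)+O(u^{n/2}L)$, we obtain
\[
\E\,\mathbf 1_\Xi\Bigl|\langle x,R(E)^2y\rangle-\frac{u^2}{1-u^2}\langle x,y\rangle\Bigr|\le u^2L\bigl(C(L/n)^{3/2}+O_t(vL)\bigr).
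\]
The event $\Xi$ increases with $E$, and on it $R(E)=\int_E^\infty R(E')^2\,dE'$. Substituting $E'=u'+1/u'$, the main term integrates to $u\langle x,y\rangle$. The error is at most
\[
\int_0^u\Bigl(\frac C{(n(1-u'))^{3/2}}+\frac{O_t(v)}{1-u'}\Bigr)du'.
\]
This gives the claim, because $\log n\le t$.
\end{proof}

Define $M_N(\zeta):=n\bigl(V^*R(2+\zeta/n^2)V-1\bigr)$. Then
\begin{equation}\label{Mdiff}
M_N(\zeta)-M_N(\zeta')=\int\Bigl(\frac1{\zeta-a}-\frac1{\zeta'-a}\Bigr)\omega_N(da).
\end{equation}
By \eqref{mass}, and since the total mass of $\sigma_N$ is $N$,
\begin{equation}\label{tail}
\E\int_{a<-L}a^{-2}\,\sigma_N(da)\le CL^{-1/2}+t^4/n.
\end{equation}
Here $t^4/n\to0$ by \eqref{small}. So \eqref{Mdiff} converges in law to the same integral against $\omega$. On the other hand, Lemma~\ref{lem:res} and \eqref{top} show that for every $\delta>0$,
\[
\lim_{\zeta'\to\infty}\limsup_{N\to\infty}\mathbb P\bigl(\|M_N(\zeta')+\sqrt{\zeta'}\|>\delta\bigr)=0.
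\]
It follows that the bracket in \eqref{defM} is Cauchy in probability. It also follows that $M_N\Rightarrow M$ at any finite set of real points, jointly with $(\nu_N,\omega_N)$.

\subsection{The deformed eigenvalues}

Compute the inertia of $\begin{pmatrix}H-E&V\\V^*&-D^{-1}\end{pmatrix}$ from each of its two Schur complements. For $E$ not an eigenvalue of $H$ this gives
\begin{equation}\label{count}
\#\{j:\mu_j>E\}=\#\{i:\lambda_i>E\}+n_+\bigl(V^*R(E)V-D^{-1}\bigr)-\#\{i:d_i<0\}.
\end{equation}

(i) Take $E=2+\zeta/n^2$, so that $n(V^*R(E)V-D^{-1})=M_N(\zeta)+n(1-D^{-1})$. For $i\in\pi$ the entry $n(1-1/d_i)$ tends to $w_i$. The other entries tend to infinity in modulus, and for large $N$ exactly $k_++\#\{i:d_i<0\}$ of them are positive.

The function $M$ is meromorphic, and $M'(\zeta)=-\sum_ig_ig_i^*(\zeta-\alpha_i)^{-2}$ is negative definite. So for all but countably many $\zeta$, the matrix in \eqref{defLambda} is almost surely invertible. Taking a Schur complement, we find that \eqref{count} converges in law to $k_+$ plus the right-hand side of \eqref{defLambda}, jointly at finitely many such $\zeta$.

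That right-hand side is nonincreasing, being a limit of counting functions. It tends to $\infty$ as $\zeta\to-\infty$. It tends to $0$ as $\zeta\to\infty$, because $M(\zeta)+\sqrt\zeta\to0$ in probability. It therefore defines the sequence $(\Lambda_j)$. Convergence of the counting functions gives (i), and also the first claim of (iii).

(ii) For $r=1$ the $\Lambda_j$ are the zeros of $M+w_1$, so they differ from all $\alpha_i$. If $\mu_j$ is not an eigenvalue of $H$, then $\tilde{\mathbf u}_j$ is proportional to $R(\mu_j)V$ and $V^*R(\mu_j)V=1/d_1$. Hence
\[
n\langle V,\tilde{\mathbf u}_j\rangle^2=\Bigl(d_1^2\int\frac{\omega_N(da)}{(n^2(\mu_j-2)-a)^2}\Bigr)^{-1}.
\]
The claim follows from (i) and \eqref{tail}.

(iii) Put $\eta:=(N(d_j-1))^{-1/2}+t^Cv$, which is $o(d_j-1)$. For fixed $L$ let $u_\pm:=1/d_j\pm L\eta$ and $E_\pm:=u_\pm+1/u_\pm$. By Lemma~\ref{lem:res} and \eqref{top}, with probability at least $1-C/L-o(1)$ we have $\lambda_1<E_\pm$ and
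\[
V^*R(E_-)V<1/d_j<V^*R(E_+)V.
\]
By \eqref{count}, $\widetilde H$ then has at least $j$ eigenvalues above $E_+$, and fewer than $j$ above $E_-$. Since $E_\pm=d_j+1/d_j+O(L\eta(d_j-1))$, this completes the proof of Theorem~\ref{thm:bbp}.\qed

\begin{thebibliography}{99}\small
\bibitem{AC} A. Adhikari and Z. Che. Edge universality of correlated Gaussians. \emph{Electron. J. Probab.} 24 (2019).
\bibitem{AEKS} J. Alt, L. Erd\H os, T. Kr\"uger and D. Schr\"oder. Correlated random matrices: band rigidity and edge universality. \emph{Ann. Probab.} 48 (2020).
\bibitem{BBP} J. Baik, G. Ben Arous and S. P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} 33 (2005).
\bibitem{BBvH} A. S. Bandeira, M. T. Boedihardjo and R. van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234 (2023).
\bibitem{BCSvH} A. S. Bandeira, G. Cipolloni, D. Schr\"oder and R. van Handel. Matrix concentration inequalities and free probability II. Two-sided bounds and applications. arXiv:2406.11453.
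\bibitem{BKNPW} A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti and R. Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.
\bibitem{BW} Z. Bao and D. Wang. Eigenvector distribution in the critical regime of BBP transition. \emph{Probab. Theory Related Fields} 182 (2022).
\bibitem{BWZ} Z. Bao, D. Wang and Y. Zhu. Eigenvector distribution of random matrices under critical finite-rank deformations. arXiv:2605.30779.
\bibitem{BV1} A. Bloemendal and B. Vir\'ag. Limits of spiked random matrices I. \emph{Probab. Theory Related Fields} 156 (2013).
\bibitem{BV2} A. Bloemendal and B. Vir\'ag. Limits of spiked random matrices II. \emph{Ann. Probab.} 44 (2016).
\bibitem{BvH} T. Brailovskaya and R. van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{BGS} A. Bykhovskaya, V. Gorin and S. Sodin. How weak are weak factors? Uniform inference for signal strength in signal plus noise models. Preprint (2025).
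\bibitem{CDF} M. Capitaine, C. Donati-Martin and D. F\'eral. The largest eigenvalues of finite rank deformation of large Wigner matrices: convergence and nonuniversality of the fluctuations. \emph{Ann. Probab.} 37 (2009).
\bibitem{FS} O. N. Feldheim and S. Sodin. A universality result for the smallest eigenvalues of certain sample covariance matrices. \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{FR} P. J. Forrester and E. M. Rains. Interrelationships between orthogonal, unitary and symplectic matrix ensembles. In \emph{Random Matrix Models and Their Applications}, MSRI Publ. 40 (2001).
\bibitem{KY1} A. Knowles and J. Yin. The isotropic semicircle law and deformation of Wigner matrices. \emph{Comm. Pure Appl. Math.} 66 (2013).
\bibitem{KY2} A. Knowles and J. Yin. The outliers of a deformed Wigner matrix. \emph{Ann. Probab.} 42 (2014).
\bibitem{LS} J. O. Lee and K. Schnelli. Local law and Tracy--Widom limit for sparse random matrices. \emph{Probab. Theory Related Fields} 171 (2018).
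\bibitem{LZ} D.-Z. Liu and G. Zou. Edge universality for inhomogeneous random matrices. arXiv:2508.17838.
\bibitem{Pec} S. P\'ech\'e. The largest eigenvalue of small rank perturbations of Hermitian random matrices. \emph{Probab. Theory Related Fields} 134 (2006).
\bibitem{RRV} J. A. Ram\'irez, B. Rider and B. Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem{Sod} S. Sodin. The spectral edge of some random band matrices. \emph{Ann. of Math.} 172 (2010).
\bibitem{Sos} A. Soshnikov. Universality at the edge of the spectrum in Wigner random matrices. \emph{Comm. Math. Phys.} 207 (1999).
\bibitem{TW} C. A. Tracy and H. Widom. On orthogonal and symplectic matrix ensembles. \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{Tro} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12 (2012).
\end{thebibliography}

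\end{document}
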